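# The manifolds of maximal Yamabe invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed connected manifold of dimension $n\ge3$ has the same Yamabe invariant as $S^n$ if and only if it is diffeomorphic to $S^n$ or to a connected sum of linear $S^{n-1}$-bundles over the circle. Among manifolds with finite fundamental group, the standard sphere is isolated by a gap depending only on $n$. In particular, $S^2\times S^2$, $\mathbb{RP}^n$ and all exotic spheres have smaller Yamabe invariant than the sphere. The proof shows that a conformal manifold with almost maximal Yamabe constant bounds an almost hyperbolic manifold of large injectivity radius.

## 1. Introduction

Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge 3$. The Yamabe constant of a conformal class $\mathfrak c$ and the Yamabe invariant of $M$ are
$$Y(M,\mathfrak c)=\inf_{g\in\mathfrak c}\frac{\int_M R_g\,dv_g}{\operatorname{vol}(g)^{(n-2)/n}},\qquad \sigma(M)=\sup_{\mathfrak c}Y(M,\mathfrak c).$$
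Aubin proved that $\sigma(M)\le\sigma(S^n)=Y_n:=n(n-1)\omega^{2/n}$, where $\omega=\operatorname{vol}(S^n)$. By the work of Aubin and Schoen, $Y(M,\mathfrak c)<Y_n$ unless $(M,\mathfrak c)$ is the round sphere; see [LP].

This strict inequality need not survive the supremum. Call $M$ a *Schottky manifold* if it is diffeomorphic to $S^n$, or to a connected sum of copies of $S^1\times S^{n-1}$ and of the mapping torus of a reflection of $S^{n-1}$. Kobayashi [Ko] and Schoen [Sc] showed that these manifolds have $\sigma=Y_n$.

### Previous results

Ammann, Dahl and Humbert [ADH2] proved that $\sigma(M')\ge\min\{\sigma(M),\Lambda_n\}$, with $\Lambda_n>0$, if $M'$ arises from $M$ by surgery of codimension at least three. In [ADH1] they proved the analogue for the spinorial invariant $\tau$, and noted that upper bounds for $\tau$ would give upper bounds for $\sigma$. Nontrivial upper bounds for positive $\sigma$ have been available only in low dimensions.

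* For $n=3$, the manifolds with $\sigma>\sigma(\mathbb{RP}^3)$ were classified by Bray–Neves [BN] and Akutagawa–Neves [AN]. The invariants of lens spaces were recently computed in [Lo, MWYZ].
* For $n=4$, LeBrun [Le1] computed $\sigma(\mathbb{CP}^2)$. Gursky and LeBrun [GL] proved $\sigma<Y_4$ for $k\mathbb{CP}^2\#m(S^1\times S^3)$ with $1\le k\le3$. These methods leave $S^2\times S^2$ open; see [Le2].
* For $n\ge5$, to our knowledge, no manifold with $0<\sigma(M)<\sigma(S^n)$ was known; compare [ADH2].

### New results

**Theorem A.** *Let $n\ge3$.*

1. *$\sigma(M)=\sigma(S^n)$ if and only if $M$ is a Schottky manifold.*
2. *There is $\varepsilon_n>0$ such that, if $\pi_1(M)$ is finite and $\sigma(M)>\sigma(S^n)-\varepsilon_n$, then $M$ is diffeomorphic to $S^n$.*
3. *For each $m$ there is $\varepsilon_{n,m}>0$ such that, if $\pi_1(M)$ is generated by $m$ elements and $\sigma(M)>\sigma(S^n)-\varepsilon_{n,m}$, then $M$ is a Schottky manifold.*

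**Corollary B.** *Let $n\ge4$.*

1. *We have $0<\sigma(M)<\sigma(S^n)$ for $\mathbb{RP}^n$, for $S^k\times S^{n-k}$ with $2\le k\le n-2$, and for every exotic sphere admitting positive scalar curvature.*
2. *For each $1\le k\le n-3$, surgery on a $k$-sphere can strictly decrease $\sigma$. Thus the threshold in [ADH2] cannot be removed.*
3. *The invariant $\sigma$ takes infinitely many positive values on $n$-manifolds, and they accumulate at $\sigma(S^n)$. In particular, $\varepsilon_{n,m}$ must depend on $m$.*

Both follow from a filling theorem with no topological hypothesis.

**Theorem C.** *For $n\ge3$ and $\eta>0$ there is $\varepsilon>0$ with the following property. If $Y(M,\mathfrak c)>Y_n-\varepsilon$, then there is a complete connected Riemannian manifold $X^{n+1}$ with*
$$|\sec_X+1|<\eta,\qquad \operatorname{inj}(X)>1/\eta,$$
*and a closed domain $\mathcal D\subset X$ with smooth strictly convex boundary, such that $X\setminus\operatorname{int}\mathcal D$ is diffeomorphic to $M\times[0,\infty)$.*

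The constants come from compactness arguments and are not explicit.

### The comparison theorem used

Apart from standard tools, we use the compact case of a theorem of Wang, Wang, Xie and Zhu. Here $\|dF\|_{\rm tr}$ is the sum of the singular values of $dF$, and the boundary of the unit ball in $\mathbb R^{n+1}$ has mean curvature $H=n$.

**Theorem 1.1** ([WWXZ, Theorem 2.1]). *Let $N^{n+1}$ be a compact oriented Riemannian manifold with positive scalar curvature. If a smooth map $F:\partial N\to S^n$ satisfies $H>\|dF\|_{\rm tr}$ everywhere, then $\deg F=0$.*

For spin $N$ this follows from classical Dirac operator arguments; compare [HM, Bä]. So the recent preprint [WWXZ] is needed only when $M$ has no finite spin cover. It is not needed for $S^2\times S^2$, $\mathbb{RP}^n$ or exotic spheres.

### Method

A *bubble* is an almost conformal identification of part of $M$ with almost all of $S^n$. Every small ball in $M$ gives one. Composing with a Möbius transformation moves a bubble to a different scale, but increases its error by a bounded factor. Our main estimate shows that this loss can be repaired when $Y(M,\mathfrak c)$ is close to $Y_n$. Bubbles can therefore be moved indefinitely, and $X$ is a smoothed version of the space of all bubbles.

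This picture resembles Donaldson's collar of concentrated instantons, and the pinching theorem of Li–Qing–Shi [LQS], where an Einstein filling is assumed to exist. The equation of minimal surface type in §5 is related to the Schoen–Yau identity [SY]. Wang and Zhang [WZ] use minimal graph coordinates for a related purpose, the stability of the positive mass theorem.

## 2. Bubbles

Let $g_0$ be the round metric, and put
$$R_0=n(n-1),\qquad a=\frac{4(n-1)}{n-2},\qquad p=\frac{2n}{n-2}.$$
We use $\Delta=\operatorname{div}\nabla$. The letters $C,c$ denote positive constants depending only on $n$, and $*$ denotes a linear combination of contractions.

For metrics $g,g'$, let $\Theta=\nabla'-\nabla$. Then
$$\operatorname{Ric}'_{ij}=\operatorname{Ric}_{ij}+\nabla_l\Theta^l_{ij}-\nabla_i\Theta^l_{lj}+\Theta^l_{lm}\Theta^m_{ij}-\Theta^l_{im}\Theta^m_{jl}.\tag{2.1}$$
If the volume densities agree, then $\Theta^l_{lj}=0$, and taking the trace gives
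$$R_{g'}=g'^{ij}\operatorname{Ric}_{ij}+\operatorname{div}W+Q,\qquad W^i=-\nabla_jg'^{ij},\qquad Q=g'^{ij}\Theta^l_{im}\Theta^m_{jl}.\tag{2.2}$$

A *bubble* on $(M,\mathfrak c)$ is a triple $b=(\Omega,f,\chi)$, where $\Omega\subset M$ is open, $f:\Omega\to S^n$ is a local diffeomorphism, and $\chi\in C_c^\infty(\Omega,[0,1])$. Put $\bar g=f^*g_0$; barred objects refer to this metric. Let $g_f$ be the metric in $\mathfrak c|_\Omega$ with volume density $d\bar v$. Set $h=g_f-\bar g$ and $N_f(y)=\#f^{-1}(y)$. The *excess* of $b$ is
$$\mathcal E(b)=\int_\Omega\big(|h|^2+|\bar\nabla h|^2+|d\chi|^2+1_{\{\chi<1\}}\big)\,d\bar v+\int_{S^n}|N_f-1|,$$
with norms taken in $\bar g$.

Let $\mathcal H$ be the real Hilbert space of square-integrable half-densities on $M$, and put
$$s_b=\chi\,(d\bar v/\omega)^{1/2}\in\mathcal H.$$
For a Möbius transformation $\gamma$, let $\gamma b=(\Omega,\gamma\circ f,\chi)$. Both $\bar g$ and $h$ are multiplied by the same smooth function of $f$. Hence
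$$\mathcal E(\gamma b)\le C_\gamma\,\mathcal E(b),\tag{2.3}$$
with $C_\gamma$ locally bounded in $\gamma$.

We write $f_*$ for the push-forward of tensor fields, obtained by summing over preimages. It does not increase $L^1$ norms, and it commutes with the covariant derivative on compactly supported fields.

**Lemma 2.1.** *Let $\zeta\in C_c^\infty(\Omega,[0,1])$ satisfy $|\int\zeta\,d\bar v-\omega|\le\omega/4$ and*
$$\int|d\zeta|\,d\bar v+\overline{\operatorname{vol}}\{0<\zeta<1\}\le\kappa\le\omega/2.$$
*Then $\|f_*\zeta-1\|_{L^1}\le C\kappa$.*

*Proof.* The mean $m$ of $f_*\zeta$ lies in $[3/4,5/4]$. The Poincaré inequality gives $\|f_*\zeta-m\|_{L^1}\le C\kappa$. Outside a set of measure $\kappa$, the function $f_*\zeta$ takes integer values. Thus $|m-1|(\omega-\kappa)\le C\kappa$. ∎

The analytic core of the paper is the following statement.

**Proposition 2.2.** *Let $0<\delta_j\to0$. Suppose that $Y(M_j,\mathfrak c_j)\ge Y_n-o(\delta_j)$, and that $b_j$ are bubbles with $\mathcal E(b_j)=O(\delta_j)$.*

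(i) *Along a subsequence there are bubbles $b_j^+$ with $\mathcal E(b_j^+)=o(\delta_j)$ and $\|s_{b_j^+}-s_{b_j}\|\to0$.*

(ii) *Let $b_j'$ be bubbles with $\mathcal E(b'_j)=O(\delta_j)$ and $\liminf\langle s_{b_j},s_{b'_j}\rangle>0$. Then there is a Möbius transformation $\gamma$ such that $\|s_{b'_j}-s_{\gamma b_j}\|\to0$ along a subsequence.*

We prove it in §§3–5. There we drop the index $j$, take $j$ large, and pass to subsequences freely. We use two small constants $\eta_0,\tau>0$ depending only on $n$. The constants $C,c$ are independent of them. Constants in asymptotic bounds such as $O(\delta)$ may depend on $\eta_0$, $\tau$ and the sequence.

## 3. A global metric adapted to a bubble

### 3.1. Trimming

Multiply $\chi$ by a cutoff function of $|h|$, so that $|h|<\eta_0$ wherever $\chi>0$. The excess remains $O(\delta)$.

Let $0\le\theta\in C_c^\infty((0,1))$ equal $1$ on $[1/4,3/4]$. The function $f_*\theta(\chi)$ has $W^{1,1}$ norm $O(\delta)$, and is nonzero on a set of measure $O(\delta)$. By the Sobolev and Hölder inequalities on $S^n$, its integral is $O(\delta^{1+1/n})$.

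Now replace $\Omega$ by $\{\chi>1/4\}$. Replace $\chi$ by a function of $\chi$ that is $0$ for $\chi\le1/3$ and $1$ for $\chi\ge2/3$. Using Lemma 2.1, we obtain
$$|h|<\eta_0\text{ on }\Omega,\qquad \overline{\operatorname{vol}}(\Omega\cap\{\chi<1\})=o(\delta),\qquad \|N_f-1\|_{L^1}=o(\delta).\tag{3.1}$$
These changes alter each $s_{\gamma b}$ by $o(1)$.

### 3.2. The metric

**Lemma 3.1.** *There is a metric $g\in\mathfrak c$ of volume $\omega$ with the following properties. On $\Omega$, write $g=u^{4/(n-2)}g_f$ and $\ell=\log u$.*

(a) *$R_g=\lambda\chi^2u^{-4/(n-2)}$ on $\Omega$, and $R_g=0$ elsewhere, where $R_0-o(\delta)\le\lambda\le R_0+O(\delta)$.*

(b) $\displaystyle\int_\Omega\big(\chi^2|d\ell|_{\bar g}^2+(u^{p/2}-1)^2\big)d\bar v+\operatorname{vol}_g(M\setminus\Omega)=O(\delta)$.

(c) *$\|R_g-R_0\|_{L^{n/2}(g)}\to0$, and $\|\varphi\|_{L^p(g)}\le C\|\varphi\|_{H^1(g)}$ for all $\varphi$.*

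*Proof.* The conformal Laplacian is positive. Its first eigenfunction for the weight $\chi^2g_f$, extended by zero, gives $g\in\mathfrak c$ of volume $\omega$ and $\lambda>0$ with $R_g\,g=\lambda\chi^2g_f$. On $\Omega$, this equation and (2.2) give
$$a\Delta_{g_f}\ell+a|d\ell|^2_{g_f}+\lambda\chi^2=R_{g_f}=R_0+\overline{\operatorname{div}}\,W+O(|h|^2+|\bar\nabla h|^2),\tag{3.2}$$
where $W=\overline{\operatorname{div}}\,h+O(|h||\bar\nabla h|)$. Here we used $\operatorname{tr}_{\bar g}h=O(|h|^2)$. Multiplying by $\chi^2$ and integrating yields
$$\frac a2\int\chi^2|d\ell|_{g_f}^2\,d\bar v+\lambda(\omega+o(\delta))\le R_0\omega+O(\delta).$$

Young's inequality with remainder reads
$$\chi^2u^2\le\tfrac2n\chi^n+\tfrac2pu^p-c\,(u^{p/2}-\chi^{n/2})^2.$$
The hypothesis on the Yamabe constant gives $R_0\omega-o(\delta)\le\int R_g\,dv_g=\lambda\int\chi^2u^2d\bar v$. Hence
$$R_0\omega-o(\delta)\le\lambda\Big(\omega+o(\delta)-c\int_\Omega(u^{p/2}-\chi^{n/2})^2d\bar v-\tfrac2p\operatorname{vol}_g(M\setminus\Omega)\Big).$$
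The two integral inequalities, with (3.1), prove (a) and (b).

By (b), the measures $R_g^{n/2}dv_g=\lambda^{n/2}\chi^nd\bar v$ and $R_0^{n/2}dv_g$ differ by $o(1)$ in total variation. This proves the first part of (c). The second follows from
$$Y(M,\mathfrak c)\|\varphi\|_p^2\le a\|\nabla\varphi\|_2^2+R_0\|\varphi\|_2^2+o(1)\|\varphi\|_p^2.\qquad∎$$

From now until the end of §5, unmarked integrals, norms and operators on $M$ refer to $g$.

### 3.3. A cutoff function

On $\Omega'=\{\chi>1/2,\ |\ell|<\eta_0\}$, put
$$k=g-\bar g,\qquad \rho^2=|k|^2+|\bar\nabla k|^2,\qquad J=d\bar v/dv_g=u^{-p}.$$
Then $|k|\le C\eta_0$ and $\int_{\Omega'}\rho^2=O(\delta)$.

**Lemma 3.2.** *There is $\zeta\in C_c^\infty(\Omega',[0,1])$ such that, with $\varrho=|\nabla\zeta|+\rho\,1_{\operatorname{supp}\zeta}$,*
$$\operatorname{vol}(\operatorname{supp}(1-\zeta))=o(\delta),\qquad\int\varrho^2=O(\delta),\qquad\int\varrho^2\varphi^2\le C\tau\|\varphi\|_{H^1}^2\quad\text{for all }\varphi.\tag{3.3}$$

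*Proof.* A product of cutoff functions of $\chi$ and $\ell$ gives $\psi\in C_c^\infty(\Omega',[0,1])$ with $\|1-\psi\|_{H^1}^2=O(\delta)$. Choose $\psi_1\in C_c^\infty(\Omega',[0,1])$ equal to $1$ near $\operatorname{supp}\psi$. Choose a smooth $\psi_2\ge0$ that vanishes on $\operatorname{supp}\psi$ and is positive on $\operatorname{supp}(1-\psi_1)$. For $m>0$, solve
$$(1-\Delta)w=A(1-w),\qquad A=\delta+\tau^{-1}\psi_1\rho^2+m\psi_2.$$
Then $0<w<1$, and $w$ minimizes $\|w\|_{H^1}^2+\int A(1-w)^2$. Comparison with $1-\psi$ bounds the minimum by $O(\delta)$, independently of $m$.

Let $m\to\infty$ with $j$ fixed. Then $1-w\to0$ in $L^2$ near $\operatorname{supp}(1-\psi_1)$. Since $\Delta(1-w)\ge-1$, the local maximum principle makes the convergence uniform on that set. Fix $m$ so large that $w>1/2$ there.

For a positive function $\phi$ one has $\int\frac{(1-\Delta)\phi}{\phi}\varphi^2\le\|\varphi\|^2_{H^1}$. Taking $\phi=\sqrt w$ gives
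$$\int\Big(\frac{A(1-w)}{2w}+\frac14|\nabla\log w|^2\Big)\varphi^2\le\|\varphi\|_{H^1}^2.$$
Let $\zeta$ be a smooth function of $\log w$, with slope at most $\sqrt\tau$, equal to $0$ for $w\ge1/2$ and to $1$ for $w\le c_\tau$, where $c_\tau>0$. The last inequality in (3.3) follows. The other two follow from $\int|\nabla w|^2=O(\delta)$ and $\int w^p=O(\delta^{p/2})$. ∎

By (3.3), $\int|\nabla\zeta|=o(\delta)$. By Lemma 3.1(b), $\int\zeta\,d\bar v\to\omega$. Lemma 2.1 therefore gives $\int\zeta\,d\bar v=\omega+o(\delta)$. Let
$$G=\{x\notin\operatorname{supp}(1-\zeta):\ \chi(x)=1,\ N_f(f(x))=1\}.$$
Then $f$ is injective on $G$, and
$$\operatorname{vol}(M\setminus G)=o(\delta),\qquad |S^n\setminus f(G)|=o(\delta),\qquad\int_G(J-1)=o(\delta).\tag{3.4}$$

### 3.4. Compactness

**Lemma 3.3.** *Let $T$ be a sequence of functions on $M$, or of tensor fields supported in $\operatorname{supp}\zeta$, bounded in $H^1$. Tensors are differentiated with $\bar\nabla$. Then a subsequence has a limit $T_\infty\in H^1(S^n)$ in the following sense: for every $1\le q<p$,*
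$$f_*(1_GT)\to T_\infty\text{ in }L^q,\qquad f_*(1_G\bar\nabla T)\rightharpoonup\nabla T_\infty\text{ in }L^2,\qquad\|T\|_{L^q(M\setminus G)}\to0.$$

*Proof.* By Lemma 3.1(c) and Kato's inequality, $T$ is bounded in $L^p$. The fields $f_*(\zeta T)$ are bounded in $W^{1,1}(S^n)$, so they subconverge in $L^1$. They and their derivatives differ by $o(1)$ in $L^1$ from $f_*(1_GT)$ and $f_*(1_G\bar\nabla T)$. The latter are bounded in $L^p$ and $L^2$ respectively. The claims follow by Hölder's inequality. ∎

The first positive eigenvalue of $S^n$ is $n$. So Lemma 3.3 implies, for large $j$,
$$\|\varphi\|_2\le\|\nabla\varphi\|_2\qquad\text{whenever }\textstyle\int\varphi=0.\tag{3.5}$$

*Proof of Proposition 2.2(ii).* Let $g'=w^{4/(n-2)}g$ be the metric that Lemma 3.1 assigns to $b'$. Then
$$-a\Delta w+R_gw=R_{g'}w^{p-1},\qquad \int w^p=\omega.$$
Since $R_g\ge0$, the functions $w$ are bounded in $H^1$. Let $w_\infty\ge0$ be their limit. It is nonzero, because $\int w^{p/2}=\omega\langle s_b,s_{b'}\rangle+o(1)$.

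Test the equation against $\zeta\cdot(\phi\circ f)$ with $\phi\in C^\infty(S^n)$, and use Lemma 3.1(c) for both metrics. In the limit,
$$-a\Delta w_\infty+R_0w_\infty=R_0w_\infty^{p-1}.$$
By Trudinger's regularity theorem and Obata's theorem (see [LP]), $w_\infty^p$ is the Jacobian of a Möbius transformation $\gamma$. Hence $\langle s_{b'},s_{\gamma b}\rangle\to\omega^{-1}\int w_\infty^p=1$. Both vectors have norm tending to $1$, so their difference tends to zero. ∎

### 3.5. Gauge fixing

Let $h_\infty$ be the limit of $\zeta h/\sqrt\delta$. It is trace-free. It is also the $L^1$ limit of $f_*h/\sqrt\delta$, so it is unaffected by trimming and by the choice of $\zeta$. Use the York decomposition
$$h_\infty=h^{TT}+(\mathcal L_\xi g_0)^\circ,$$
where $h^{TT}\in H^1$ is trace-free and divergence-free, $\xi\in H^2$, and $^\circ$ denotes the trace-free part.

Choose smooth $\xi_j\to\xi$ in $H^2$, and let $\phi_j$ be the time-$\sqrt{\delta_j}$ flow of $\xi_j$. If the convergence is slow enough, then $\phi_j\to\mathrm{id}$ in $C^2$, and
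$$\phi_j^*g_0=g_0+\sqrt\delta\,\mathcal L_{\xi_j}g_0+o(\sqrt\delta)\quad\text{in }C^1.$$
Replacing $f$ by $\phi_j\circ f$ changes $h$ by $-\sqrt\delta\,f^*(\mathcal L_{\xi_j}g_0)^\circ+o(\sqrt\delta)$ in $H^1$. The excess remains $O(\delta)$, and $s_b$ changes by $o(1)$. After repeating §§3.1–3.4, we may assume that **$h_\infty$ is trace-free and divergence-free**.

Let $\ell_\infty$ be the limit of $\zeta\ell/\sqrt\delta$. Testing (3.2) against $\delta^{-1/2}\zeta\cdot(\phi\circ f)$ gives
$$a\Delta\ell_\infty=\operatorname{div}\operatorname{div}h_\infty=0.$$
Since $J=e^{-p\ell}$, (3.4) shows that $\ell_\infty$ has mean zero. Thus $\int_{\operatorname{supp}\zeta}\ell^2=o(\delta)$, and $\zeta k/\sqrt\delta$ also has limit $h_\infty$.

Put $r=\min\{R_g,2R_0\}-R_0$. On $G$ we have $R_g=\lambda J^{2/n}$, so
$$r=\lambda-R_0+\tfrac{2\lambda}n(J-1)+O(\ell^2).$$
Consequently,
$$R_g\ge R_0+r,\qquad|r|\le R_0,\qquad\int r^2=o(\delta),\qquad\int r\ge-o(\delta).\tag{3.6}$$

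## 4. A comparison inequality

For a function $V$ on $M$, let $\mu(V)$ be the lowest eigenvalue of $-\Delta+V$. The next proposition is our only use of Theorem 1.1.

**Proposition 4.1.** *Let $\tilde g$ be smooth metrics with the same volume density as $g$, and with $\frac12g\le\tilde g\le2g$. Suppose that $d:=\int_{\operatorname{supp}\zeta}|\tilde g-\bar g|^2=O(\delta)$. Then*
$$\mu(R_{\tilde g})\le R_0+Cd+o(\delta).$$

*Proof.* **Step 1: extending $f$.** Let $B=\operatorname{supp}\zeta\cap\operatorname{supp}(1-\zeta)$. By the maximal inequality on $S^n$, there is $q\in f(G)$ such that $d_q=\operatorname{dist}(f,q)$ satisfies
$$\operatorname{vol}(B\cap\{d_q<s\})\le C\operatorname{vol}(B)\,s^n\qquad\text{for all }s>0.$$
It follows that $\int_Bd_q^{-1}=o(\delta)$. It also follows that, for every measurable set $A$,
$$\int_{B\cap A}d_q^{-2}\le C\operatorname{vol}(B)^{2/n}\operatorname{vol}(A)^{2/p}.$$
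Applying the Sobolev inequality to the dyadic truncations of $|\varphi|$, we get
$$\int_Bd_q^{-2}\varphi^2\le C\operatorname{vol}(B)^{2/n}\sum_{i\in\mathbb Z}4^i\operatorname{vol}\{|\varphi|>2^i\}^{2/p}\le o(1)\|\varphi\|_{H^1}^2.\tag{4.1}$$

Define
$$F=\exp_{-q}\big(\zeta\exp_{-q}^{-1}f\big).$$
This equals $f$ near $f^{-1}(q)$ and equals $-q$ off $\operatorname{supp}\zeta$, so it extends to a smooth map $M\to S^n$. The point $q$ is a regular value with exactly one preimage. Thus $\deg F=\pm1$ if $M$ is orientable.

If $M$ is not orientable, lift $F$ to the orientation cover. On the sheet over $\Omega$ where $f$ reverses orientation, compose it with a reflection fixing $\pm q$. The resulting smooth map has degree $2$ and the same singular values. In this case, the metric constructed in Step 3 is lifted to that cover.

**Step 2: the trace norm.** Let $V=\|dF\|_{\rm tr}$, computed with $\tilde g$. Off $\operatorname{supp}(1-\zeta)$, the singular values have product $J$, so
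$$V=n+(J-1)+O(|\tilde g-\bar g|^2).$$
On $B$ we have $V\le C(|\nabla\zeta|+d_q^{-1})$, and off $\operatorname{supp}\zeta$ we have $V=0$. Hence $V\le n+V_1+V_2$, where $V_1$ is uniformly bounded, $V_2=V1_B$, and by (3.4)
$$\Big|\int V_1\Big|+\int V_1^2\le Cd+o(\delta),\qquad\int V_2=o(\delta).$$
By (3.3), (4.1) and the Sobolev inequality, $(|V_1|+V_2)^2\le C\tau(1-\Delta)$ as quadratic forms. The square root is operator monotone, so
$$|V_1|+V_2\le C\sqrt\tau\,(1-\Delta)^{1/2}.$$

Write $\varphi=\bar\varphi+\varphi_0$, with $\bar\varphi$ constant and $\int\varphi_0=0$. Put $\|\varphi_0\|_{1/2}^2=\langle(1-\Delta)^{1/2}\varphi_0,\varphi_0\rangle$. Expand $V_1\varphi^2$, and use $V_2\varphi^2\le2V_2(\bar\varphi^2+\varphi_0^2)$. For any prescribed $c_1=c_1(n)>0$ and sufficiently small $\tau$, this gives
$$\int V\varphi^2\le(n+Cd+o(\delta))\|\varphi\|_2^2+\tfrac12c_1\|\varphi_0\|_{1/2}^2.\tag{4.2}$$

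**Step 3: the cylinder.** Suppose $\mu(R_{\tilde g})\ge R_0+\Lambda$ with $0\le\Lambda\le1$. Let $N=M\times[0,L]$ with metric $\tilde g+ds^2$, and let $a'=4n/(n-1)$. Since $a'\ge4$,
$$-a'\Delta_{\tilde g}+R_{\tilde g}\ge-\Delta+R_0+\Lambda.$$
Let $\Phi$ be a function on $N$ with $\Phi(\cdot,0)=\varphi$. Expand it in eigenfunctions of $-\Delta$, with eigenvalues $\lambda_i$, and minimize each coefficient over $[0,L]$. Using $a'R_0=4n^2$, $R_0\ge a'$ and (3.5), we obtain
$$\begin{aligned}\int_N\big(a'|d\Phi|^2+R_{\tilde g}\Phi^2\big)&\ge\tanh L\sum_i\sqrt{a'(R_0+\Lambda+\lambda_i)}\;\hat\varphi_i^{\,2}\\&\ge2\tanh L\,\big((n+c_1\Lambda)\|\varphi\|_2^2+c_1\|\varphi_0\|_{1/2}^2\big)\end{aligned}$$
for a dimensional constant $c_1>0$.

Suppose that $c_1\Lambda$ exceeds the error $Cd+o(\delta)$ in (4.2). For large $L$, the form
$$\int_N\big(a'|d\Phi|^2+R_{\tilde g}\Phi^2\big)-2\int_{\partial N}V\Phi^2$$
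is then positive definite. Here we extend $F$ by a constant, and $V$ by zero, on $M\times\{L\}$. The form remains positive definite when $V$ is replaced by a slightly larger smooth function.

The first eigenfunction $\Phi>0$ of the resulting Robin problem satisfies
$$-a'\Delta_N\Phi+R_{\tilde g}\Phi>0,\qquad \tfrac{a'}2\partial_\nu\Phi>V\Phi.$$
Thus $\Phi^{4/(n-1)}(\tilde g+ds^2)$ has positive scalar curvature and satisfies $H>\|dF\|_{\rm tr}$. This contradicts Theorem 1.1. ∎

## 5. Improving a bubble

We apply Proposition 4.1 to two deformations of $g$. The first shows that $h_\infty=0$. The second controls the energy that is lost in passing to the limit.

### 5.1. Preliminary estimates

Put $E=\operatorname{Ric}_g-(n-1)g$. For a small symmetric contravariant tensor $T$, define
$$\tilde g^{-1}=e^\phi(g^{-1}-T),\qquad e^\phi=\det(I-T)^{-1/n}.$$
This metric has the volume density of $g$. Note that
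$$e^\phi\big(R_0-(n-1)\operatorname{tr}T\big)=R_0+\tfrac{n-1}2|T^\circ|^2+O(|T|^3).$$
So (2.2) and (3.6) give
$$R_{\tilde g}\ge R_0+r+\tfrac{n-1}2|T^\circ|^2-C|T|(|r|+|T|^2)-e^\phi\langle E,T\rangle+\operatorname{div}W+Q,\tag{5.1}$$
with $W,Q$ as in (2.2) for the pair $g,\tilde g$.

On $\operatorname{supp}\zeta$, let $\Theta=\nabla-\bar\nabla=O(\rho)$. By (2.1), a symmetric tensor $T'$ supported there satisfies
$$\langle E,T'\rangle=\operatorname{div}(\Theta*T')+\Theta*\nabla T'-(n-1)\langle k,T'\rangle+O(\rho^2|T'|).\tag{5.2}$$

Call a sequence of functions $S$ *negligible* if it is uniformly bounded and $\int S^2=o(\delta)$. To estimate $\mu$, it suffices to use test functions $\varphi\ge0$ with $\int\varphi^2=\omega$. Put $D=\int|\nabla\varphi|^2$. For every vector field $W$, every $0<t\le1$ and every negligible $S$,
$$\int(\operatorname{div}W+2|W|^2)\varphi^2\ge-\tfrac12D,\tag{5.3}$$
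$$\int t(\varrho+\varrho^2)|\varphi^2-1|+\int t^2\varrho^2\varphi^2\le\tfrac1{10}D+Ct^2\int\varrho^2,\tag{5.4}$$
$$\int|S||\varphi^2-1|+\int S^2\varphi^2\le o(1)D+o(\delta).\tag{5.5}$$
The first inequality is integration by parts. For the others, put $\xi=\varphi-1$. By (3.5), $\|\xi\|_{H^1}^2\le3D$. Hence $\int\varrho^2\xi^2\le C\tau D$ and $\int S^2\xi^2\le\|S\|_n^2\|\xi\|_p^2=o(1)D$. Now use $|\varphi^2-1|\le2|\xi|+\xi^2$ and the Cauchy–Schwarz inequality.

### 5.2. The limit $h_\infty$ vanishes

Fix a smooth trace-free, divergence-free symmetric tensor $K$ on $S^n$. Take
$$T=-\sqrt\delta\,\zeta\,f^*K,$$
with indices raised by $\bar g$. The conditions on $K$ give
$$|\phi|+|\nabla\phi|+|W|\le C_K(\sqrt\delta\,\varrho+\delta).$$
By (5.1) and (5.2), we have $R_{\tilde g}\ge R_0+r+\operatorname{div}W'+S$, where
$$|W'|\le C_K(\sqrt\delta\,\varrho+\delta),\qquad|S|\le C_K\big(\sqrt\delta(\varrho+\varrho^2+|r|)+\delta\big),$$
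$$\int S=\int\Big(\tfrac{n-1}2|T|^2-e^\phi\langle E,T\rangle+Q\Big)+o(\delta).$$
Estimates (5.3)–(5.5) and (3.6) now give
$$\omega\big(\mu(R_{\tilde g})-R_0\big)\ge\int S-o(\delta).$$

Define $\mathsf q(K,K')=\int_{S^n}(\langle\nabla K,\nabla K'\rangle+2\langle K,K'\rangle)$. On trace-free, divergence-free tensors, the linearization of $\operatorname{Ric}-(n-1)g$ at $g_0$ is $\frac12(\nabla^*\nabla+2)$. So (5.2) and Lemma 3.3 give
$$-\delta^{-1}\int e^\phi\langle E,T\rangle\to\tfrac12\mathsf q(h_\infty,K).$$
The formula for $Q$ gives
$$\delta^{-1}\int Q\to\int_{S^n}\Big(-\tfrac14|\nabla K|^2+\tfrac12\nabla_lK_{im}\nabla_mK_{il}\Big)=-\tfrac14\|\nabla K\|_2^2-\tfrac n2\|K\|_2^2.$$
Also $\delta^{-1}\int|T|^2\to\|K\|_2^2$ and $d/\delta\to\|h_\infty-K\|_2^2$. Proposition 4.1 therefore yields
$$\tfrac12\mathsf q(h_\infty,K)-\tfrac14\mathsf q(K,K)\le C\|h_\infty-K\|_2^2.$$
Let $K\to h_\infty$ in $H^1$. We get $\mathsf q(h_\infty,h_\infty)\le0$, so $h_\infty=0$. Thus
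$$\int_{\operatorname{supp}\zeta}|k|^2=o(\delta).\tag{5.6}$$

### 5.3. New coordinates

Write $f=(x_0,\dots,x_n)$. Let $\mathcal I:(T\Omega',\bar g)\to(T\Omega',g)$ be the positive symmetric isometry. Put
$$\bar v_\alpha=\zeta x_\alpha,\qquad U_\alpha=\zeta\,\mathcal I(\bar\nabla x_\alpha).$$
Then
$$|U_\alpha|\le1,\qquad\sum_\alpha U_\alpha\otimes U_\alpha=\zeta^2g^{-1},\qquad|\nabla U_\alpha+\bar v_\alpha I|\le C\varrho.\tag{5.7}$$
We usually suppress the index $\alpha$.

Fix a smooth concave function $z:[0,\infty)\to[0,5)$ with $z'>0$ and $z(s)=s$ for $s\le4$. Let $\beta(\xi)=z(|\xi|)\xi/|\xi|$. Solve on $M$
$$\operatorname{div}Z=v-(n+1)\bar v,\qquad Z=\beta(\nabla v).\tag{5.8}$$
A smooth solution exists by the continuity method. Indeed, the maximum principle gives $|v|\le n+1$. Differentiating the equation gives
$$\tfrac12\operatorname{div}\big(d\beta\,\nabla|\nabla v|^2\big)\ge|\nabla v|^2-(n+1)\langle\nabla\bar v,\nabla v\rangle+\operatorname{Ric}(Z,\nabla v).$$
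Since $|Z|<5$, this bounds $|\nabla v|$ at its maximum. The bound depends on $j$, and is used only for existence.

The field $\bar Z=\zeta J\bar\nabla x$ satisfies $\operatorname{div}\bar Z=-nJ\bar v+O(|\nabla\zeta|)$. Thus
$$\operatorname{div}(Z-\bar Z)=v-\bar v+n(J-1)\bar v+O(|\nabla\zeta|).$$
Moreover, $\bar Z=U+O(\zeta|k|)$ and $\nabla\bar v=U+O(\zeta|k|+|\nabla\zeta|)$. Multiply by $v-\bar v$, integrate, and use (5.6). The result is
$$\int\langle Z-U,\nabla v-U\rangle+\tfrac12\int(v-\bar v)^2\le C\int\zeta|k||\nabla v-U|+o(\delta).$$
The map $\beta$ is monotone, and is the identity on the unit ball about $U$. So the first integrand is at least $\min\{|\nabla v-U|^2,|\nabla v-U|\}$. Since $|k|\le C\eta_0$, we can absorb the right side and obtain
$$\int\min\{|\nabla v-U|^2,|\nabla v-U|\}+\int(v-\bar v)^2=o(\delta).\tag{5.9}$$

In particular, the function
$$\epsilon=|Z-U|+|v-\bar v|+|r|$$
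is negligible, and $\epsilon\ge1$ wherever $|Z|\ge2$.

Define
$$A=\nabla Z+vI,\qquad y=\operatorname{tr}A=(n+1)(v-\bar v),\qquad P=\operatorname{tr}(A^2),\qquad\vartheta=\langle\nabla v-Z,Z\rangle\ge0.$$
By (5.9), $\int\vartheta=o(\delta)$. Also,
$$\operatorname{div}(vZ)=|Z|^2+\vartheta+vy-nv^2.$$
Since $vZ$ is bounded, integration by parts gives $\int\vartheta\xi^2\le C\|\xi\|_{H^1}^2$ for every function $\xi$. For the test functions of §5.1, it follows that
$$\int\vartheta\varphi^2\le CD+o(\delta).\tag{5.10}$$
Combine the formula for $\operatorname{div}(vZ)$ with the identity
$$\operatorname{div}(\nabla_ZZ-Z\operatorname{div}Z)=\operatorname{Ric}(Z,Z)+\operatorname{tr}\big((\nabla Z)^2\big)-(\operatorname{div}Z)^2.$$
This gives
$$-E(Z,Z)=P-\operatorname{div}(AZ-yZ)+(n-1)vy-y^2-(n-1)\vartheta.\tag{5.11}$$

Where $|Z|<4$, we have $P=|A|^2=|\nabla^2v+vg|^2$. Where $Z\ne0$, write $Z=z\nu$ with $|\nu|=1$. Let $\mathrm{II}$ and $\nabla^\top$ be the second fundamental form and tangential gradient of the level sets of $v$. Put $s=|\nabla v|$ and $\dot\nu=\nabla_\nu\nu=\nabla^\top\log s$. Then $\nabla^\top z=sz'(s)\dot\nu$ and $0<sz'\le z$. Hence
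$$P=|z\,\mathrm{II}+vI|^2+(\partial_\nu z+v)^2+2z\langle\dot\nu,\nabla^\top z\rangle,\qquad z\langle\dot\nu,\nabla^\top z\rangle\ge|\nabla^\top z|^2.\tag{5.12}$$
In particular, $P\ge0$ everywhere. Also $|\nabla|Z||^2\le C(P+\epsilon^2)$ wherever $|Z|\ge2$.

### 5.4. The Hessian estimate

**Lemma 5.1.** *For each $\alpha$, we have $\mu(P_\alpha)=o(\delta)$.*

*Proof.* Let $\kappa$ be a cutoff function of $|Z|$, equal to $1$ for $|Z|\le3$ and to $0$ for $|Z|\ge7/2$. Fix a small $t>0$, and take
$$T=t\,(Z\otimes Z-\kappa\,U\otimes U)$$
in §5.1. Then $|T|\le Ct\epsilon$. By (5.6) and Proposition 4.1,
$$\mu(R_{\tilde g})\le R_0+o(\delta).\tag{5.13}$$

**Step 1: the error terms.** We claim that, pointwise,
$$|\nabla\phi|^2+|W-te^\phi(AZ-yZ)|^2+|Q|+t|\langle\nabla\phi,AZ-yZ\rangle|\le Ct^2(P+\varrho^2+\epsilon^2).\tag{5.14}$$
Where $|Z|<4$, (5.7) gives $|\nabla T|\le Ct(|A|+\varrho+\epsilon)$, which proves the claim there.

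Where $|Z|>7/2$, we have $T=tz^2\nu\otimes\nu$ and $\epsilon\ge1$. By (5.12), $P+1$ controls $|\mathrm{II}|^2$, $|\nabla z|^2$ and $\langle\dot\nu,\nabla^\top z\rangle$. It need not control $|\dot\nu|^2$, so we must check that this term does not occur.

Here $\phi$ is a function of $z$ with derivative $O(t)$. Furthermore,
$$W=te^\phi\nabla_ZZ+O(t+|\nabla\phi|),\qquad AZ-yZ=\nabla_ZZ+O(1),\qquad\nabla_ZZ=z(\partial_\nu z)\nu+z^2\dot\nu.$$
These formulas bound every term in (5.14) except $Q$.

The term $Q$ is an $O(n-1)$-invariant quadratic form in $(\mathrm{II},\partial_\nu z,\nabla^\top z,\dot\nu)$, with coefficients $O(t^2)$. By invariance, $\dot\nu$ can occur only through $\langle\dot\nu,\nabla^\top z\rangle$ and $|\dot\nu|^2$. To find the coefficient of $|\dot\nu|^2$, set the other variables to zero. Then $\nabla_l\tilde g_{ij}$ is a multiple of $\nu_l(\nu_i\dot\nu_j+\dot\nu_i\nu_j)$. The difference of the two connections is therefore a multiple of $\nu_i\nu_j\dot\nu^l$. Since $\dot\nu\perp\nu$, formula (2.2) gives $Q=0$. This proves (5.14).

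**Step 2: the scalar curvature.** By (5.2) and (5.7),
$$E(U,U)=\operatorname{div}W_1+S_1,\qquad |W_1|\le C\varrho,\qquad|S_1|\le C(\varrho+\varrho^2).$$
Therefore
$$te^\phi\kappa E(U,U)=\operatorname{div}(te^\phi\kappa W_1)+tS_1+t(e^\phi\kappa-1)S_1-t\langle\nabla(e^\phi\kappa),W_1\rangle.$$
We have $|e^\phi\kappa-1|\le Ct\epsilon+1_{\{|Z|\ge3\}}$ and $|\nabla\kappa|\le C(\sqrt P+\epsilon)1_{\{|Z|\ge3\}}$. So the last two terms are bounded in absolute value by
$$\tfrac t8P+Ct^2(P+\varrho^2)+Ct\varrho^21_{\{|Z|\ge3\}}+C\epsilon^2.$$

Put $W_2=W-te^\phi(AZ-yZ)+te^\phi\kappa W_1$. Insert the preceding estimate, (5.11) and (5.14) into (5.1). For small $t$, we obtain
$$\begin{aligned}R_{\tilde g}\ge{}&R_0+r+\operatorname{div}W_2+2|W_2|^2+\tfrac t2P+t\big(S_1+(n-1)vy\big)\\&-C\big(t^2\varrho^2+t\varrho^21_{\{|Z|\ge3\}}+t\vartheta+\epsilon^2\big).\end{aligned}$$

Let $\kappa_1$ be a cutoff function of $|Z|$, equal to $0$ for $|Z|\le2$ and to $1$ for $|Z|\ge3$. Applying (3.3) to $\kappa_1\varphi$ gives
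$$\int_{\{|Z|\ge3\}}\varrho^2\varphi^2\le C\tau\Big(D+\int(P+\epsilon^2)\varphi^2\Big).$$
For small $\tau$, the term containing $P$ is absorbed by $\frac t2P$. Now use (3.6), (5.3)–(5.5) and (5.10). With
$$m_\alpha=\int\big(E(U_\alpha,U_\alpha)+(n-1)v_\alpha y_\alpha\big),$$
they give
$$D+\int(R_{\tilde g}-R_0)\varphi^2\ge\tfrac14D+\tfrac t4\int P\varphi^2+tm_\alpha-Ct^2\int\varrho^2-o(\delta).$$
Comparing with (5.13) and dividing by $t$, we find
$$\tfrac\omega4\,\mu(P_\alpha)+m_\alpha\le Ct\int\varrho^2+o(\delta).\tag{5.15}$$

**Step 3: summing over $\alpha$.** By (5.7) and (3.6),
$$\sum_\alpha\int E(U_\alpha,U_\alpha)=\int\zeta^2(R_g-R_0)\ge-o(\delta).$$
Next, use $y=\operatorname{div}Z+nv$, integration by parts, (5.6) and (5.9):
$$\begin{aligned}\int vy&=\int(2\bar v-v)y+o(\delta)\\&=\int\big(|Z-\zeta\nabla x|^2+\vartheta-n(v-\bar v)^2+\zeta^2(nx^2-|\nabla x|^2)\big)+o(\delta)\\&=\int\zeta^2(nx^2-|\nabla x|^2)+o(\delta).\end{aligned}$$
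We have $\sum x_\alpha^2=1$ and $\sum|\nabla x_\alpha|^2=n+2(J-1)+O(|k|^2)$. So (3.4) and (5.6) give $\sum_\alpha\int v_\alpha y_\alpha=o(\delta)$.

Thus $\sum m_\alpha\ge-o(\delta)$. Sum (5.15) over $\alpha$, divide by $\delta$, let $j\to\infty$, and then let $t\to0$. Since each $\mu(P_\alpha)$ is nonnegative, the lemma follows. ∎

### 5.5. Proof of Proposition 2.2(i)

Let $w_\alpha>0$ be the ground state of $-\Delta+P_\alpha$, normalized by $\int w_\alpha^2=\omega$. By Lemma 5.1 and (3.5),
$$\|w_\alpha-1\|_{H^1}^2+\int P_\alpha w_\alpha^2=o(\delta).$$
Let $\mathbf v=(v_0,\dots,v_n)$, and consider
$$\Xi=\Big(|\mathbf v|^2-1,\ \ \sum_\alpha v_\alpha\,dv_\alpha,\ \ \sum_\alpha dv_\alpha\otimes dv_\alpha-g\Big).$$
Where $\zeta=1$, the vectors $(x_\alpha,U_\alpha)$ form an orthonormal basis of $\mathbb R\oplus TM$. So (5.9) gives $\int\min\{|\Xi|^2,1\}=o(\delta)$.

Let $\Omega^+=\{|\Xi|<1/10,\ w_\alpha>1/2\text{ for all }\alpha\}$. On this set, $P_\alpha=|\nabla^2v_\alpha+v_\alpha g|^2$. Differentiating $\Xi$ gives
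$$|\nabla\Xi|^2\le C\Big(|\Xi|^2+\sum_\alpha P_\alpha\Big).$$
Hence $\int_{\Omega^+}(|\Xi|^2+|\nabla\Xi|^2)=o(\delta)$.

Put $f^+=\mathbf v/|\mathbf v|$ on $\Omega^+$. The tensor $(f^+)^*g_0-g$ is a smooth function of $\Xi$ that vanishes at $\Xi=0$. The map $f^+$ is a local diffeomorphism, and its distortion $h^+$ has squared $H^1$ norm $o(\delta)$.

A product of cutoff functions of $|\Xi|$ and of the $w_\alpha$ gives $\chi^+\in C_c^\infty(\Omega^+,[0,1])$ with
$$\int|\nabla\chi^+|^2+\operatorname{vol}\{\chi^+<1\}=o(\delta).$$
Lemma 2.1 then gives $\|N_{f^+}-1\|_{L^1}=o(\delta)$. So $b^+=(\Omega^+,f^+,\chi^+)$ has excess $o(\delta)$. Both $s_{b^+}$ and $s_b$ are within $o(1)$ of $(dv_g/\omega)^{1/2}$. ∎

## 6. Proof of Theorem C

It suffices to consider a sequence with $Y(M_j,\mathfrak c_j)\to Y_n$, and to prove the conclusion for large $j$. Choose $0<\delta_j\to0$ with $Y_n-Y(M_j,\mathfrak c_j)=o(\delta_j)$. Dropping $j$ again, set
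$$\mathcal B=\{s_b:\mathcal E(b)\le\delta\}\subset\mathcal H.$$
All $o(1)$ estimates below are uniform over $\mathcal B$, because Proposition 2.2 applies to arbitrary sequences of bubbles.

### 6.1. Local models

Fix a base point $o\in\mathbb H^{n+1}$. For $y=\gamma^{-1}o$, put
$$\Phi(y)=(\operatorname{Jac}\gamma/\omega)^{1/2}\in L^2(S^n).$$
This is the embedding by the Poisson kernel used in [BCG]. It is smooth, injective, and equivariant for the unitary action of the Möbius group on half-densities. So it induces a constant multiple of the hyperbolic metric. We divide all induced metrics below by this constant.

Moreover, $\langle\Phi(y),\Phi(y')\rangle\to0$ as $\operatorname{dist}(y,y')\to\infty$. Hence the image of $\Phi$ has a tubular neighbourhood of uniform radius. On it, every derivative of the nearest-point projection is bounded.

A *model* in $\mathcal H$ is the composition of $\Phi$ with a linear isometric embedding $L^2(S^n)\to\mathcal H$.

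**Lemma 6.1.** *For each $s\in\mathcal B$ there is a model $\Phi_s$, with $\Phi_s(o)=s+o(1)$, such that:*

(a) *for each fixed $L$, the set $\Phi_s(B_L(o))$ lies within $o(1)$ of $\mathcal B$;*

(b) *the set $\mathcal B\cap B_1(s)$ lies within $o(1)$ of the image of $\Phi_s$.*

*Proof.* Let $s=s_b$. Choose a measurable set $G\subset\{\chi=1\}$ on which $f$ is injective, such that $|S^n\setminus f(G)|=O(\delta)$ and $M\setminus G$ has positive measure. Pull-back of half-densities identifies $L^2(f(G))$ with $L^2(G)$. Extend this identification to an isometric embedding of $L^2(S^n)$.

The resulting model satisfies $\Phi_s(\gamma^{-1}o)=s_{\gamma b}+o(1)$, locally uniformly in $\gamma$. Now (a) follows from (2.3) and Proposition 2.2(i). Part (b) follows from Proposition 2.2(ii). ∎

### 6.2. Gluing the models

We use a standard construction from manifold reconstruction; compare [FIKLN].

Fix $\theta>0$ much smaller than $1$ and than the tubular radius of the models. Let $\{s_i\}$ be a maximal $\theta$-separated subset of $\mathcal B$. Let $\Sigma_i$ be the image of $\Phi_{s_i}$, and let $\pi_i$ be the nearest-point projection onto $\Sigma_i$. Let $Q_i(x)$ be the orthogonal projection onto the normal space of $\Sigma_i$ at $\pi_i(x)$.

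By Lemma 6.1(b), the balls $B_{4\theta}(s_i)$ have bounded overlap. So the $2\theta$-neighbourhood of $\mathcal B$ carries a subordinate partition of unity $\psi_i$, with uniformly bounded derivatives of each order.

If $\|s_i-s_l\|\le10\theta$, Lemma 6.1 shows that $\Sigma_i$ and $\Sigma_l$ lie within $o(1)$ of each other in $B_{1/2}(s_i)$. Hence $\pi_i-\pi_l=o(1)$ on $B_{10\theta}(s_i)$. All derivatives are bounded, so by interpolation $\pi_i-\pi_l$ and $Q_i-Q_l$ are $o(1)$ in every $C^m$ norm on $B_{6\theta}(s_i)$.

Put $\Pi=\sum\psi_i\pi_i$. Let $Q(x)$ be the spectral projection of $\sum\psi_i(x)Q_i(x)$ for the part of its spectrum near $1$. Define
$$X=\{x:\ \operatorname{dist}(x,\mathcal B)<\theta,\quad Q(x)(x-\Pi(x))=0\}.$$
Near $s_i$, the map $Q_i(x)$ is injective on the range of $Q(x)$. So the defining equation is equivalent to
$$Q_i(x)Q(x)(x-\Pi(x))=0.$$
The left side differs from $x-\pi_i(x)$ by $o(1)$ in every $C^m$ norm. Apply the implicit function theorem in the normal discs of $\Sigma_i$. It shows that $X\cap B_{3\theta}(s_i)$ is a normal graph over $\Sigma_i$, with all $C^m$ norms $o(1)$.

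Thus $X$ is a smooth $(n+1)$-dimensional submanifold, at Hausdorff distance $o(1)$ from $\mathcal B$. It is closed in $\mathcal H$, hence complete. Its sectional curvature is $-1+o(1)$. On a neighbourhood of uniform radius it has a nearest-point projection $\pi_X$ with bounded derivatives.

By Lemma 6.1(a) and interpolation, $\pi_X\circ\Phi_s-\Phi_s=o(1)$ in $C^m(B_L(o))$, for all fixed $m$ and $L$. So $\pi_X\circ\Phi_s$ embeds $B_L(o)$ almost isometrically in $X$. Every point of $X$ is within $o(1)$ of the centre of such a ball. The lengths of noncontractible loops in $X$ therefore tend uniformly to infinity. Since the curvature is negative, $\operatorname{inj}(X)\to\infty$.

### 6.3. The collar

Fix any $g\in\mathfrak c$. For $x\in M$, large $\Lambda$ and small $r>0$, define a bubble on $\Omega=B_g(x,3\Lambda r)$ as follows. The map $f$ is $r^{-1}\exp_x^{-1}$ followed by inverse stereographic projection. The cutoff is $\chi_0(\operatorname{dist}(x,\cdot)/\Lambda r)$, where $\chi_0=1$ on $[0,1]$ and $\chi_0=0$ on $[2,\infty)$. The associated half-density $\Psi(x,r)$ does not depend on a choice of orthonormal frame at $x$, and is smooth in $(x,r)$.

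As $r\to0$, the excess tends, uniformly in $x$, to a number that is $O(\Lambda^{2-n})$. Choose $\Lambda=\Lambda_j\to\infty$ so that this number is less than $\delta$.

Give $M\times(0,\infty)$ the metric $\hat g=r^{-2}(g+dr^2)$. Choose $r_0=r_0(j)$ sufficiently small. Then $\Psi(x,r)\in\mathcal B$ for $r\le 2r_0$. By rescaling, we may also arrange the following on every ball of fixed $\hat g$-radius centred in $M\times(0,2r_0]$: the metric $\hat g$ is $o(1)$-close to the hyperbolic metric, and $\Psi$ takes values in $\mathcal B$ and is $o(1)$-close to a model, in every $C^m$ norm.

As in §6.2, the map $\iota=\pi_X\circ\Psi$ is then a local diffeomorphism. It is injective on these balls, and it pulls back the metric of $X$ to $\hat g+o(1)$ in $C^2$.

If $(x,r)$ and $(x',r')$ are far apart for $\hat g$, then either $|\log(r/r')|$ or $\operatorname{dist}(x,x')/\max\{r,r'\}$ is large. In either case, $\Psi(x,r)$ and $\Psi(x',r')$ are almost orthogonal. Hence $\iota$ is a proper embedding of $M\times(0,2r_0]$.

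Replace $X$ by the component containing this collar, and set
$$\mathcal D=X\setminus\iota(M\times(0,r_0)).$$
For $\hat g$, the slices $\{r=\text{const}\}$ have all principal curvatures equal to $1$ with respect to the normal $-r\partial_r$. So $\partial\mathcal D$ is strictly convex. This proves Theorem C. ∎

## 7. Proofs of Theorem A and Corollary B

Take $X$ and $\mathcal D$ from Theorem C, with $\eta\le3/4$. Let $\tilde X$ be the universal cover of $X$. Let $\hat M$ be a component of the preimage of $\partial\mathcal D$, and let $\Gamma$ be its stabilizer. Then $M\cong\hat M/\Gamma$, and $\Gamma$ is a quotient of $\pi_1(M)$. By Cartan's fixed point theorem, $\Gamma$ is torsion-free.

Let $\hat{\mathcal D}$ be the complement in $\tilde X$ of the open collar $\hat M\times(0,\infty)$. It is closed, connected and locally convex, hence convex. The distance $d_{\hat{\mathcal D}}$ to it is convex, and is smooth where it is positive. The hypersurface $\hat M_1=\{d_{\hat{\mathcal D}}=1\}$ is equivariantly diffeomorphic to $\hat M$.

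Choose a smooth convex function $\psi$ with $\psi=0$ on $(-\infty,1/2]$ and $\psi(1)=1$. For $x\in\hat{\mathcal D}$ and $R>0$, put
$$K_R=\big\{\psi(d_{\hat{\mathcal D}})+\psi(\operatorname{dist}(x,\cdot)-R)\le1\big\}.$$
This is a compact convex body with smooth boundary, and $\partial K_R$ agrees with $\hat M_1$ in $B_R(x)$. Radial projection from any interior point of $K_R$ is a diffeomorphism from $\partial K_R$ to the unit tangent sphere at that point.

### Proof of Theorem A(2)

If $\pi_1(M)$ is finite, then $\Gamma$ is trivial. Whenever $\Gamma$ is trivial, $\hat M_1\cong M$ is compact. For large $R$ it is then open and closed in $\partial K_R\cong S^n$. Hence $M$ is diffeomorphic to $S^n$. ∎

### Proof of Theorem A(3)

We may assume that $\Gamma$ is nontrivial and generated by $m$ elements. Groups with few generators and large displacement are known to be free [KW]. We need the diffeomorphism type of $M$, so we construct a fundamental domain directly. We use carrier graphs, as in [Wh].

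**Step 1: a graph with long edges and definite angles.** Consider finite connected graphs $\mathcal G$ with $b_1(\mathcal G)\le m$, together with maps to $\hat{\mathcal D}/\Gamma$ that are geodesic on edges and surjective on $\pi_1$. If $\mathcal G$ has $N$ edges, define its cost to be
$$\operatorname{length}(\mathcal G)+d_1+\dots+d_N.$$
Here $d_i=2$ for $i>3m$. The numbers $d_{3m},\dots,d_1\ge2$ are chosen in this order, each sufficiently large in terms of $m$ and the preceding one. We then take $\eta$ so small that $2/\eta\ge\max_i d_i$.

Choose $\mathcal G$ with cost within $1$ of the infimum. It has no vertex of valence one and no null-homotopic loop edge. It has no vertex of valence two unless it is a single loop. Indeed, in each case we could remove an edge without increasing the length. Hence $N\le3m$.

Collapsing a non-loop edge of length $l$ increases the total length by at most $2Nl$, and saves $d_N$. Loop edges have length at least $2/\eta$. So every edge has length at least $(d_N-1)/6m$.

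Put $s=d_{N+1}+3$. By the choice of $d_N$, all edges are longer than $2s$. Consider two distinct edge germs at a vertex, lifted to $\tilde X$. Suppose that their points at distance $s$ from the vertex are within distance $1$ of each other. Subdivide the first edge at that point, and slide the end of the second edge to the new vertex. This saves length at least $s-1$ and adds one edge. It lowers the cost by at least $2$, which is impossible.

Since $\sec\ge-2$, all angles between distinct germs are therefore at least some $\theta>0$ depending only on $d_{N+1}$. By the choice of $d_N$, the edges are as long as we wish in terms of $\theta$.

**Step 2: a tiling.** Let $\mathcal T$ be the universal covering tree of $\mathcal G$, mapped equivariantly to $\hat{\mathcal D}$. For an oriented edge $e$, let $m_e$ be its midpoint and $\xi_e$ its unit tangent there. Define
$$H_e=\exp_{m_e}\{w:\langle w,\xi_e\rangle\ge0\}.$$
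The two orientations of an edge give complementary half-spaces with a common smooth wall.

Suppose that $e$ starts at $x$ and has length $l$. By triangle comparison with curvature $-1/4$, the set $H_e$ lies outside $B_{l/2}(x)$, and is seen from $x$ within an angle $C\exp(-l/4)$ of $e$. By Step 1, the half-spaces of distinct edges starting at $x$ are therefore at distance at least $1$ from each other.

For each vertex $x$ of $\mathcal T$, put
$$V_x=\tilde X\setminus\bigcup_{e\text{ starting at }x}\operatorname{int}H_e.$$
Along a reduced edge path the half-spaces are nested, and consecutive walls are at distance at least $1$. So the sets $V_x$ form a locally finite tiling of $\tilde X$ with dual graph $\mathcal T$. In terms of the combinatorial distance $d_{\mathcal T}$,
$$\operatorname{dist}(V_x,V_{x'})\ge d_{\mathcal T}(x,x')-1.\tag{7.1}$$
In particular, $\pi_1(\mathcal G)\to\Gamma$ is an isomorphism.

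**Step 3: the pieces of $M$.** Since $\hat M_1/\Gamma$ is compact, $\hat M_1$ lies within bounded distance of the vertices. By (7.1), each $\hat M_1\cap V_x$ is compact.

Take $K_R$ centred at $x$, with $R$ large. For each edge $e$ starting at $x$, radial projection from $m_e$ identifies $\partial K_R\cap H_e$ with a closed hemisphere. Thus $\partial K_R\cap V_x$ is a standard sphere with the interiors of finitely many disjoint smooth discs removed. In particular, it is connected.

The set $\hat M_1\cap V_x$ is open and closed in $\partial K_R\cap V_x$. So it is either empty or the whole of it. In the second case it meets every wall of $V_x$, and the neighbouring pieces are nonempty too. Hence the second case holds for every $x$.

Radial projection from $m_e$ parametrizes $\hat M_1\cap\partial H_e$ by the unit sphere of $\xi_e^\perp$. This parametrization is equivariant, and it extends over the removed disc for each of the two adjacent pieces.

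So $M$ is obtained from standard spheres, one for each vertex of $\mathcal G$, by one $0$-surgery for each edge. By the disc theorem of Palais and Cerf, $M$ is a Schottky manifold. ∎

### Proof of Theorem A(1)

Schottky manifolds have $\sigma=Y_n$ by [Ko, Sc]. The converse follows from part (3), since $\pi_1(M)$ is finitely generated. ∎

### Proof of Corollary B

Part (1) follows from Theorem A(2), because $\sigma(M)>0$ exactly when $M$ admits positive scalar curvature.

For part (2), surgery on a standard $k$-sphere in $S^n$ gives $S^{k+1}\times S^{n-k-1}$, and part (1) applies.

For part (3), choose closed hyperbolic surfaces $S_i$ with injectivity radius tending to infinity. They exist because surface groups are residually finite. The manifolds $M_i=S_i\times S^{n-2}$ have non-free fundamental groups, so $\sigma(M_i)<Y_n$. We show that $\sigma(M_i)\to Y_n$, using the model spaces of [ADH1, ADH2].

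Fix $0<t<1$. The metric $g_t=t^{-2}g_{\rm hyp}+g_{S^{n-2}}$ has scalar curvature
$$R_t=(n-2)(n-3)-2t^2>0.$$
On $\mathbb H^2\times S^{n-2}$, the metric $g_1$ is conformal to $S^n\setminus S^1$. Moreover,
$$|du|_{g_t}^2\ge t^2|du|_{g_1}^2,\qquad R_t\ge t^2R_1,\qquad dv_{g_t}=t^{-2}dv_{g_1}.$$
So the Yamabe quotient of every nonzero $H^1$ function on $(\mathbb H^2\times S^{n-2},g_t)$ is at least $t^2Y_n$.

Let $u_i>0$ be Yamabe minimizers on $(M_i,g_t)$, with
$$\|u_i\|_p=1,\qquad-a\Delta u_i+R_tu_i=y_iu_i^{p-1},\qquad y_i=Y(M_i,[g_t]).$$
They are bounded in $H^1$, and $\max u_i^{p-2}\ge R_t/Y_n$. Centre at maximum points, and pass to a subsequence with $y_i\to y_\infty=\liminf y_i$.

If the maxima are bounded, we obtain a nonzero $H^1$ solution $u$ on $(\mathbb H^2\times S^{n-2},g_t)$ with $\|u\|_p\le1$. Its Yamabe quotient is $y_\infty\|u\|_p^{p-2}$, so $y_\infty\ge t^2Y_n$. If the maxima are unbounded, rescaling gives a nonzero finite-energy solution on $\mathbb R^n$, and the same argument gives $y_\infty\ge Y_n$.

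Hence $\liminf\sigma(M_i)\ge t^2Y_n$. Letting $t\to1$ completes the proof. ∎
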